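# Onsager's first-order transition for freely rotating hard rods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hard spherocylinders of length 1 and diameter ε that move and rotate freely in three-dimensional space. We prove that for every sufficiently small fixed ε the system has a first-order phase transition. At a critical activity the density jumps, and the local distribution of orientations jumps from isotropic to nematic. We also prove that Onsager's functional gives the exact limit of the pressure as ε → 0 at every activity. With an arbitrarily weak cubic anisotropy we obtain long-range orientational order. The proofs use no cluster expansion and no reflection positivity.

## 1. Introduction

### 1.1 Previous results

Onsager [1] predicted in 1949 that long hard rods undergo a first-order transition from an isotropic to a nematic fluid. He truncated the virial series at second order and argued that the truncation is exact for infinitely thin rods. Rigorous work has mostly concerned substitutes for his model.

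* **Finitely many orientations.** Heilmann and Lieb [2] proved orientational order in lattice models with attraction. Jauslin and Lieb [3] proved that one of these is nematic, and He [4] enlarged the parameter range and treated further models. For purely hard cores, nematic order is known in two dimensions [5–8], and for plates with six orientations in ℝ³ [9].
* **Continuous orientations.** Orientational order is known for reflection positive lattice models with attraction [10]. Transitions are known after a mean-field or Kac limit has been taken [11, 12].
* **Onsager's functional.** It has been derived with controlled errors at small density, where the virial series is known to converge [13]. Its bifurcations are studied in [14, 15].

Phase transitions in the continuum are known for special interactions, such as two-species exclusion [16], many-body Kac potentials [17] and interlocking nonconvex bodies [18]. One is also known for hard disks in the hyperbolic plane [19]. To our knowledge, none has been proved for congruent convex hard bodies in Euclidean space. We prove one for Onsager's own model.

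### 1.2 Results

A *rod* $a=(x,u)$, with $u\in S^2$, is the set of points within distance $\varepsilon/2$ of the segment $\{x+su:|s|\le\frac12\}$. Write $a\sim b$ if two rods intersect. Let $du$ be the uniform probability measure on $S^2$, and put $da=dx\,du$ and $N=1/\varepsilon$.

We work on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$, with $L$ a power of 2. The grand-canonical measure $\mathbb P$ at activity $zN$ has partition function
$$\Xi=\sum_{n\ge0}\frac{(zN)^n}{n!}\int \mathbf 1\{a_i\not\sim a_k\text{ for all }i<k\}\,da_1\cdots da_n .$$
It is standard that the pressure $p_\varepsilon(z)=\lim_{L\to\infty}\varepsilon L^{-3}\log\Xi$ exists and is convex in $\log z$. Its one-sided derivatives $d^\pm_\varepsilon(z)$ with respect to $\log z$ are the number densities, multiplied by $\varepsilon$.

Onsager's functional, for $m\ge0$ on $S^2$, is
$$f_z(m)=\int\Big(m\log\frac mz-m\Big)du+\frac12\langle m,Km\rangle,\qquad Km(u)=\int2|u\times u'|\,m(u')\,du'.$$
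Let $p_0(z)=-\min f_z$, and let $\mathcal M(z)\subset C(S^2)$ be the set of minimizers.

**Proposition 1.1.** *There is $z_*>0$ such that $\mathcal M(z)$ consists of one constant function for $z<z_*$ and contains no constant for $z>z_*$. Moreover $\mathcal M(z_*)=\{d_I\}\cup\mathcal N$, where $d_I$ is a constant, $\mathcal N$ is nonempty and compact, and*
$$d_N:=\min_{m\in\mathcal N}\int m\,du>d_I .$$
*Every $m\in\mathcal N$ has nonzero nematic tensor $\int(u\otimes u-\frac13\mathrm{Id})\,m\,du$.*

For $r\in\mathbb N$ and $x\in\mathbb Z^3$, define the local distribution of orientations
$$\omega_{r,x}=\frac{\varepsilon}{r^3}\sum_{i:\ x_i\in x+[0,r)^3}\delta_{u_i}.$$
We identify $m$ with $m\,du$. The distance between two measures is the supremum of $|\int g\,d\omega-\int g\,d\omega'|$ over 1-Lipschitz $g$ with $|g|\le1$.

**Theorem A (Onsager's functional is exact).** *For every $z>0$ and $r\in\mathbb N$, as $\varepsilon\to0$,*
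$$p_\varepsilon(z)\to p_0(z),\qquad \limsup_{L\to\infty}\mathbb E\,\mathrm{dist}(\omega_{r,0},\mathcal M(z))\to0 .$$

Theorem A alone does not give a transition at any positive $\varepsilon$, since smooth functions can converge to a function with a corner. Our main result does.

**Theorem B (first-order transition).** *There are activities $z_\varepsilon\to z_*$ such that*
$$\lim_{\varepsilon\to0}d_\varepsilon^-(z_\varepsilon)=d_I<d_N\le\liminf_{\varepsilon\to0}d_\varepsilon^+(z_\varepsilon).$$
*In particular, for every sufficiently small $\varepsilon>0$, the pressure $p_\varepsilon$ is not differentiable at $z_\varepsilon$. Furthermore, for all $r\in\mathbb N$ and $\eta>0$ there is $\zeta>0$ such that, for all small $\varepsilon$,*
$$\limsup_{L\to\infty}\mathbb E\,\mathrm{dist}(\omega_{r,0},d_I)\le\eta\quad\text{if }z_*-\zeta\le z<z_\varepsilon,$$
$$\limsup_{L\to\infty}\mathbb E\,\mathrm{dist}(\omega_{r,0},\mathcal N)\le\eta\quad\text{if }z_\varepsilon<z\le z_*+\zeta .$$

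For $\beta\ge0$, the *$\beta$-model* is obtained by replacing $du$ everywhere by the probability measure proportional to $e^{\beta(u_1^4+u_2^4+u_3^4)}du$. All orientations remain allowed, and the three axes remain equivalent. Let $A_i(x)$ be the event that $x+[0,1)^3$ contains rod centres and that the mean of $u_i^2$ over these rods exceeds $0.9$.

**Theorem C (long-range order).** *For every $\beta>0$, every sufficiently large $z$, and $i=1,2,3$,*
$$\lim_{\varepsilon\to0}\ \liminf_{L\to\infty}\ \inf_{x\in\mathbb Z^3}\mathbb P\big(A_i(0)\cap A_i(x)\big)=\tfrac13 .$$

Since $\mathbb P(A_i(x))\le\frac13$ by symmetry, thin rods spontaneously select one axis throughout the system.

These theorems rest on the following statement, which says that the whole torus is in a single phase.

**Theorem D.** *Fix $\beta\ge0$ and $z_0>0$. The set $\mathcal M(z_0)$ has finitely many connected components $\mathcal M_1,\dots,\mathcal M_q$. Given $r\in\mathbb N$ and $\eta>0$, there are $\zeta,\varepsilon_0,L_0>0$ with the following property. If $|z-z_0|\le\zeta$, $\varepsilon\le\varepsilon_0$ and $L\ge L_0$, then $|\varepsilon L^{-3}\log\Xi-p_0(z_0)|\le\eta$, and there is a function $\Theta\in\{1,\dots,q\}$ of the configuration with*
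$$\mathbb E\,\mathrm{dist}(\omega_{r,x},\mathcal M_\Theta)\le\eta\qquad\text{for all }x\in\mathbb Z^3 .$$

**What is not proved.** For $\beta=0$, the dense phase is shown to be nematic over any prescribed number of rod lengths. Breaking of the continuous rotation symmetry at infinite distance remains open. We also do not prove the exact absence of positional order, and our threshold for $\varepsilon$ is not explicit.

### 1.3 Method

Section 3 shows that two textures from the same component $\mathcal M_j$ can be joined much more cheaply than two different phases. Section 4 shows that the coarse-grained rod system is governed by Onsager's functional, up to a nonlocal remainder whose surface effects are small.

Section 5 proves a Peierls estimate from these two facts, without any decay of correlations within the phases. This matters because the nematic phase is expected to be massless. The key step is an upper bound on partition functions in arbitrary regions. In a smallest region violating the bound, the Peierls estimate holds automatically, so that region is almost purely in one phase. Pasting it into the torus then contradicts the variational principle.

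We borrow several ideas. Coarse-grained contours follow [17]. Inductive stability bounds are basic to Pirogov–Sinai theory [20], as used in [3]. Lemma 4.1 is a velocity averaging estimate [21], and Lemma 4.2 is a case of Poisson approximation by compensators [22]. Our use of compactness is related to [23], and the induction in Proposition 4.3 resembles the proof of the Lovász local lemma.

**Conventions.** In Sections 2.1 and 3–5 we fix $\beta\ge0$ and $z_0>0$, and constants $C$ may depend on them. We write $f,p_0,\mathcal M$ for the objects at $z_0$, and set
$$\phi(t)=t\log(t/z_0)-t,\qquad M=4z_0 .$$
For a cube $Q$, $kQ$ is the concentric cube with $k$ times the side. Unit cubes have integer corners.

## 2. Onsager's functional

### 2.1 The set of minimizers

**Lemma 2.1.**

1. *$\mathcal M$ is nonempty, and each $m\in\mathcal M$ satisfies $m=z_0e^{-Km}$. Hence minimizers are uniformly Lipschitz and lie in $[z_0e^{-2z_0},z_0]$, and $\mathcal M$ is compact in $C(S^2)$.*
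2. *If $0\le m_n\le M$ and $f(m_n)\to-p_0$, then the $L^2$ distance from $m_n$ to $\mathcal M$ tends to 0.*
3. *$\mathcal M$ has finitely many components. For each $\kappa>0$ there is $w\in\mathbb N$ such that any two points of one component are the ends of a chain $m_0,\dots,m_w\in\mathcal M$ with $\sum_k\|m_k-m_{k-1}\|_\infty^2\le\kappa$.*

*Proof.* Truncating $m$ at $z_0$ does not increase $f$. On $\{0\le m\le M\}$, $f$ is weakly lower semicontinuous in $L^2$, because $\phi$ is convex and $K$ is compact. So a minimizing sequence in this set has a subsequence converging weakly to a minimizer, with convergence of $\int\phi$. Since $\phi''\ge1/M$, the convergence is strong.

Differentiating along segments shows that a minimizer $m$ also minimizes the convex functional $m'\mapsto\int\phi(m')+\langle m',Km\rangle$. This gives $m=z_0e^{-Km}$ and completes 1 and 2.

For 3, fix $m_0\in\mathcal M$. The map $G(m)=m-z_0e^{-Km}$ is real analytic on $C(S^2)$, and its derivative $1+m_0K$ at $m_0$ is Fredholm. Let $P$ be a projection onto the range of this derivative. By the implicit function theorem, $\{PG=0\}$ is a finite-dimensional analytic manifold near $m_0$. Inside it, $\mathcal M$ is the real analytic set $\{f=-p_0\}$.

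Every point of a real analytic set can be joined to all nearby points of the set by rectifiable paths within the set [24, §§2 and 6]. So the classes of the relation "joined by a rectifiable path in $\mathcal M$" are open. By compactness they are finite in number, and they are the components. To obtain the chains, take a finite $\sqrt{\kappa/4}$-net in each component and finely subdivide a rectifiable path between each pair of net points. ∎

### 2.2 Proof of Proposition 1.1

Here $\beta=0$. On spherical harmonics of degree $l$, $K$ has eigenvalue $k_l=\int_{-1}^1\sqrt{1-t^2}\,P_l(t)\,dt$. Thus $k_0=\pi/2$, $k_2=-\pi/16$, and $k_l=0$ for odd $l$.

We have $k_l\le0$ for $l\ge1$. Indeed, $1-\sqrt{1-t^2}$ has nonnegative Taylor coefficients, and the kernels $(u\cdot u')^n$ are positive semidefinite. Parseval's identity $\sum(2l+1)k_l^2=8/3$ then gives $|k_l|<1/30$ for $l\ge4$.

The best constant $d=d(z)$ solves $de^{\pi d/2}=z$. Its pressure is $p_{\rm iso}=d+\frac\pi4d^2$, whose derivative in $\log z$ is $d$. Write a minimizer as $m=\bar m+g$, with $\bar m=\int m$. The Euler–Lagrange equation gives
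$$p_0=\bar m+\tfrac12\langle m,Km\rangle=\bar m+\tfrac\pi4\bar m^2+\tfrac12\langle g,Kg\rangle. \tag{2.1}$$
If $\langle g,Kg\rangle=0$, then $Kg=0$ and $m$ is constant. Since $p_0\ge p_{\rm iso}$, it follows that $\bar m\ge d(z)$, strictly so if $m$ is nonconstant.

The mass $\bar m$ is a subgradient of the convex function $\log z\mapsto p_0$. Hence $p_0-p_{\rm iso}$ is nondecreasing. It vanishes for $z<1/2$, where $m\mapsto ze^{-Km}$ is a contraction. It is positive when $d\ge16/\pi$, because
$$f_z\big(d+sdP_2(u_3)\big)-f_z(d)=\frac{s^2}{10}\Big(d-\frac{\pi d^2}{16}\Big)-\frac{d\,s^3}{105}+O(s^4).$$
Let $z_*$ be its last zero, and let $d_I=d(z_*)<16/\pi$. For $z<z_*$ every minimizer has mass $d(z)$, so it is constant.

The operator $1+d_IK$ is invertible. So for $z$ near $z_*$, the constant $d(z)$ is the only solution of the Euler–Lagrange equation in a fixed neighbourhood of $d_I$. Thus $d_I$ is isolated in $\mathcal M(z_*)$, and any limit of minimizers as $z\downarrow z_*$ is a nonconstant minimizer. Therefore $\mathcal N$ is nonempty and compact, and $d_N>d_I$.

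Finally, suppose $m\in\mathcal N$ has zero nematic tensor, so that $g$ has no component of degree 2. From $|u\times u'|\ge1-(u\cdot u')^2$ we get $\langle m,Km\rangle\ge\frac43\bar m^2$. Since $p_0(z_*)<80/\pi$, (2.1) gives $\bar m<5.5$.

The part of $-K$ in degrees at least 4 is a positive semidefinite kernel with diagonal value $3\pi/16$. By Cauchy–Schwarz,
$$\|Kg\|_\infty^2\le-\tfrac{3\pi}{16}\langle g,Kg\rangle\le\tfrac{3\pi}{16}\big(\tfrac\pi2-\tfrac43\big)\bar m^2<2.06^2 .$$
Hence $m=\bar me^{-Kg}/\int e^{-Kg}\le5.5\,e^{2.06}<44$. It follows that
$$\tfrac1{30}\|g\|_2^2\ge-\langle g,Kg\rangle=\int g\log\frac m{\bar m}\ge\int\frac{2g^2}{m+\bar m}\ge\tfrac1{25}\|g\|_2^2,$$
which is impossible because $g\ne0$. ∎

## 3. The inhomogeneous functional

A *profile* is a measurable function $\rho(x,u)$ with values in $[0,M]$. Write $\|\rho\|_A=\int_A\int|\rho|\,du\,dx$. We regard each $m\in\mathcal M$ as a profile independent of $x$. Define
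$$\bar\rho(y,u)=\int_{-1/2}^{1/2}\rho(y+su,u)\,ds,\qquad T\rho=\overline{K\bar\rho},$$
$$\mathcal E(\rho)=\tfrac12\langle\rho,T\rho\rangle,\qquad F(\rho)=\int\phi(\rho)\,da+\mathcal E(\rho).$$
On the torus, $F(\rho)=\int_\Lambda e(\rho;y)\,dy-p_0L^3$, where the *excess* is
$$e(\rho;y)=p_0+\int\!\!\int_{-1/2}^{1/2}\phi(\rho(y+su,u))\,ds\,du+\tfrac12\langle\bar\rho(y,\cdot),K\bar\rho(y,\cdot)\rangle .$$
Since $\phi''\ge1/M$,
$$e(\rho;y)\ge\frac1{2M}\int\!\!\int_{-1/2}^{1/2}|\rho(y+su,u)-\bar\rho(y,u)|^2\,ds\,du+\big[f(\bar\rho(y,\cdot))+p_0\big]. \tag{3.1}$$
Both terms on the right are nonnegative. We will use two further properties.

* **(E1)** $e(\rho;y)$ is at most a constant $C_1$ and depends only on $\rho$ within distance $\frac12$ of $y$. It is uniformly continuous in $\rho$ for the supremum norm. Its integral over a bounded set is uniformly continuous for the $L^1$ norm on the $\frac12$-neighbourhood of that set.
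* **(E2)** If $|\rho-m|\le t$ within distance $\frac12$ of $y$, for some $m\in\mathcal M$, then $e(\rho;y)\le Ct^2$. This is Taylor's formula, since $m$ is bounded below and $\phi'(m)+Km=0$.

**Lemma 3.1 (rigidity).** *For all $r,\delta>0$ there are $r',c>0$ such that every profile on $\mathbb R^3$ with $\int_{[-r',r']^3}e\le c$ satisfies $\|\rho-m\|_{[-r,r]^3}\le\delta$ for some $m\in\mathcal M$.*

*Proof.* Otherwise there is a sequence of counterexamples with $e\to0$ in $L^1_{\rm loc}$. Write $\approx$ when a difference tends to 0 along this sequence, locally in $L^1$ in all variables.

By (3.1), $\rho(y+su,u)\approx\bar\rho(y,u)$ for $|s|\le\frac12$. Comparing two values of $s$ gives $\rho(y+su,u)\approx\rho(y,u)$ for $|s|\le\frac12$. By the triangle inequality the same holds for $s$ in any bounded interval. In particular $\rho\approx\bar\rho$.

By (3.1) and Lemma 2.1(2), $\bar\rho(y,u)\approx m_y(u)$ for a measurable choice of $m_y\in\mathcal M$. Hence $m_{y+su}(u)\approx m_y(u)$. Writing $\hat x=x/|x|$ and using polar coordinates,
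$$m_x(\widehat{x-y})\approx m_y(\widehat{x-y}).$$

Fix $t\gg r$, and average over $y\in[-r,r]^3$ and $t\le|x|\le2t$. There $|\widehat{x-y}-\hat x|\le Cr/t$. Since minimizers are uniformly Lipschitz, the average of $|m_x(\hat x)-m_y(\hat x)|$ is at most $Cr/t+o(1)$.

Consequently the average of $\|m_y-m_{y'}\|_{L^1(S^2)}$ over $y,y'\in[-r,r]^3$ is at most $Cr/t+o(1)$. As $t$ is arbitrary, this average tends to 0. For a suitable $y'$ we get $\|\rho-m_{y'}\|_{[-r,r]^3}\to0$, a contradiction. ∎

Let $\ell$ be a power of 2, and let $L$ be much larger. Divide $\Lambda$ into *blocks* $Q_v=\ell v+[0,\ell)^3$, indexed by a discrete torus $\mathbb T$. Distances in $\mathbb T$ are in the supremum norm, and vertices at distance 1 are *adjacent*. For $V\subset\mathbb T$:

* $V^c$ is its complement, and $V^{(k)}$ is its $k$-neighbourhood;
* $\partial V$ is the set of vertices of $V$ adjacent to $V^c$;
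* $[V]$ is the union of its blocks, and $\rho_V=\rho\mathbf 1_{[V]}$.

Put
$$e_v(\rho)=\frac1{27}\int_{3Q_v}e(\rho;y)\,dy,\qquad\text{so that}\qquad\sum_ve_v=\int_\Lambda e,\qquad\int_{[V]}e\le\sum_{v\in V^{(1)}}e_v .$$

**Proposition 3.2 (labels and gluing).** *For every $\gamma>0$ there are $\ell\ge2$, $\tau>0$ and translation covariant labels $\theta_v(\rho)\in\{0,1,\dots,q\}$, depending only on $\rho$ in $5Q_v$, with the following properties.*

*(a) $\theta_v=0$ if and only if $e_v>\tau$. Nonzero labels of adjacent vertices agree. If $m\in\mathcal M_j$ and $\|\rho-m\|_{5Q_v}$ is below a fixed positive threshold, then $\theta_v=j$.*

*(b) For all $U\subset\mathbb T$ and profiles $\rho,\rho'$, there is a profile $\tilde\rho$ that equals $\rho'_U+\rho_{U^c}$ outside $[(\partial U)^{(1)}]$, equals $\rho$, $\rho'$ or an element of $\mathcal M$ on each unit cube, and satisfies*
$$\int_\Lambda e(\tilde\rho)\le\int_{[U^{(1)}]}e(\rho')+\int_{[(U^c)^{(1)}]}e(\rho)+\gamma\tau|\partial U|+6C_1\ell^2\,n_{\rm mis}.$$
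*Here $n_{\rm mis}$ counts the $v\in\partial U$ for which $\theta_v(\rho)=\theta_v(\rho')\ne0$ fails.*

*Proof.* Call $x\in\mathbb Z^3$ *$(r,\delta)$-flat of type $j$* if $\|\rho-m\|_{x+[-r,r]^3}\le\delta$ for some $m\in\mathcal M_j$. Fix $\delta_0>0$ smaller than the $L^1$ distance between any two components of $\mathcal M$. Then a $(1,\delta_0)$-flat point has a unique type, and two such points that are nearest neighbours have the same type.

We choose parameters in this order: $\eta$ small, $\kappa=\gamma\eta/36$, $w$, a power of two $r\ge10w$, $\delta_1\le\delta_0$, and $\ell$ large. We set $\tau=\eta\ell^2$.

*Labels.* Suppose $e_v\le\tau$. By Lemma 3.1, for large $\ell$ at most $C\eta\ell^2$ lattice points of $2Q_v$ fail to be $(1,\delta_0)$-flat. So the set $A_j$ of $(1,\delta_0)$-flat points of type $j$ has at most $C\eta\ell^2$ boundary edges within $2Q_v$.

The isoperimetric inequality in a discrete cube [25] states that a subset with $k$ boundary edges, or its complement, has at most $Ck^{3/2}$ points. For small $\eta$ the sets $A_1,\dots,A_q$ cannot all be that small. Hence one $A_j$ omits at most $C\eta^{3/2}\ell^3$ points.

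By Lemma 3.1 again, only $O(\ell^2)$ points fail to be $(r,\delta_1)$-flat. So for large $\ell$:
$$\text{all but }C_2\eta^{3/2}\ell^3\text{ lattice points of }2Q_v\text{ are }(r,\delta_1)\text{-flat of type }j. \tag{3.2}$$
The constant $C_2$ depends only on $z_0$ and $\beta$. We take $\eta$ so small that $C_2\eta^{3/2}<\frac12$ and $12C_1C_2\eta^{1/2}\le\gamma/2$.

Define $\theta_v=j$ in this case, and $\theta_v=0$ if $e_v>\tau$. For adjacent $v,v'$, the cubes $2Q_v$ and $2Q_{v'}$ share at least $\ell^3$ lattice points. Thus (a) follows from (3.2) and (E1).

*Layered profiles.* Let $m',m$ lie in one component, and take a chain $m'=m_0,\dots,m_w=m$ from Lemma 2.1. Consider the profile equal to $m'$ for $x_1<0$, to $m_k$ for $k-1\le x_1<k$, and to $m$ for $x_1\ge w$. By (E2), we can choose $w$ and the chain so that its total excess per unit area is at most $\kappa$.

*Gluing.* Choose $s$ uniformly in $\mathbb Z^3\cap[-\ell/2,\ell/2)^3$. Start with $\rho'$ on $[U]+s$ and $\rho$ elsewhere. The boundary of $[U]+s$ consists of faces of the cubes $Q_v+s$ with $v\in\partial U$. Cut these faces into squares of side $r$.

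Call a square *matched* if its centre is $(r,\delta_1)$-flat for both $\rho'$ and $\rho$, with minimizers $m',m$ of the same type. For a matched square, take the concentric square of side $r-4w$ and the slab of thickness $w$ on its outer side. Insert the layered profile from $m'$ to $m$ in this slab. The slabs are disjoint, so this defines $\tilde\rho$.

Points $y$ whose $\frac12$-neighbourhood sees only $\rho'$, or only $\rho$, are covered by the two integrals in (b). Every other point lies within distance $w+1$ of a square $S$, in the supremum norm. There are three cases.

* Points within distance $3w$ of an edge of $S$ contribute at most $Cw^2r$. This is at most $\kappa r^2$ for large $r$.
* If $S$ is matched, then near the remaining points $\tilde\rho$ is within $2\delta_1$ in $L^1$ of the layered profile. By (E1) they contribute at most $2\kappa r^2$ for small $\delta_1$.
* If $S$ is unmatched, the remaining points lie within distance $\frac12$ of $S$. They contribute at most $C_1r^2$.

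A vertex $v\in\partial U$ has at most $6(\ell/r)^2$ squares. The centre of each is uniformly distributed on $\ell^3$ lattice points of $2Q_v$. If $\theta_v(\rho)=\theta_v(\rho')\ne0$, then by (3.2) each square is unmatched with probability at most $2C_2\eta^{3/2}$. The expected cost of $v$ is then at most
$$6\ell^2\big(3\kappa+2C_1C_2\eta^{3/2}\big)\le\gamma\tau .$$
Any other $v\in\partial U$ costs at most $\gamma\tau+6C_1\ell^2$. Some value of $s$ therefore gives (b). ∎

## 4. From rods to profiles

Let $1/h\in\mathbb N$. Partition $\Lambda\times S^2$ into *cells* $c$. Each cell is the product of a cube of the $h$-grid and a patch from a fixed finite partition of $S^2$ into sets of positive measure and diameter at most $h$. Write $|c|$ for the measure of $c$, $\langle g\rangle_c$ for the average of $g$ on $c$, and $\Pi$ for the operator that averages on cells.

In this section $z_0/2\le z\le2z_0$. The symbol $o(1)$ refers to $\varepsilon\to0$ with the meshes fixed, uniformly in everything else.

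### 4.1 Two lemmas

Let $T_\varepsilon g(a)=N\int\mathbf 1\{a\sim b\}\,g(b)\,db$.

**Lemma 4.1.** *Let $\varepsilon\le\min(h,\frac1{10})$.*

1. *$T_\varepsilon$ has norm at most 3 on $L^1$ and on $L^\infty$.*
2. *On $L^2$, $\|T_\varepsilon-T\|\le C\varepsilon$ and $\|T(1-\Pi)\|=\|(1-\Pi)T\|\le C\sqrt h$.*
3. *If $g\ge0$ and $\Pi g\le M$, then $\langle T_\varepsilon g\rangle_c\le C_3$ for every cell $c$, with $C_3$ independent of $h$ and $\varepsilon$.*

*Proof.* Rods $(x,u)$ and $(x',u')$ intersect exactly when $x'-x$ is within $\varepsilon$ of the parallelogram $\{su+s'u':|s|,|s'|\le\frac12\}$. This region has volume
$$2\varepsilon|u\times u'|+2\pi\varepsilon^2+\tfrac43\pi\varepsilon^3, \tag{4.1}$$
which gives 1.

Replacing the region by the prism of thickness $2\varepsilon$ over the parallelogram changes $T_\varepsilon$ by $O(\varepsilon)$ in norm, by Schur's test. At wave vector $\xi$, the operator $T$ has kernel
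$$k_\xi(u,u')=2|u\times u'|\,\mathrm{sinc}(\xi\cdot u/2)\,\mathrm{sinc}(\xi\cdot u'/2).$$
Its Hilbert–Schmidt norm is at most $2\int\mathrm{sinc}^2(\xi\cdot u/2)\,du\le C/(1+|\xi|)$. The prism kernel has an extra factor $1+O(\varepsilon|\xi|)$. Hence $\|T_\varepsilon-T\|\le C\varepsilon$.

The same bound shows that translating $Tg$ by $y$ changes it by at most $C|y|\,\|g\|_2$. So spatial averaging changes it by at most $Ch\|g\|_2$. The kernel $k_\xi$ is $C(1+|\xi|)$-Lipschitz in $u$. So angular averaging changes it, in Hilbert–Schmidt norm, by at most
$$C\min\{h(1+|\xi|),\,(1+|\xi|)^{-1}\}\le C\sqrt h .$$
This proves 2.

For 3, fix a rod $b$ and a direction $u$. The centres $x$ with $(x,u)\sim b$ lie within $\varepsilon$ of a plane. So $b$ intersects a fraction at most $C\varepsilon/h$ of the rods in $c$.

Now fix $a_0\in c$. If a rod in a cell $c'$ meets a rod in $c$, then every rod in $c'$ has its axis within $6h$ of the axis of $a_0$. By (4.1), with $6h$ in place of $\varepsilon$, such cells have total measure at most $Ch$. Thus $\langle T_\varepsilon g\rangle_c\le N\cdot(C\varepsilon/h)\cdot CMh$. ∎

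**Lemma 4.2.** *Let $Y_1,\dots,Y_n\in\{0,1\}$ be adapted to a filtration $(\mathcal F_k)$, let $p_k=E[Y_k\mid\mathcal F_{k-1}]$, and let $g\ge0$ be $\mathcal F_0$-measurable. Then*
$$\big|P(Y_1=\dots=Y_n=0)-Ee^{-g}\big|\le E\Big|\sum_kp_k-g\Big|+E\sum_kp_k^2 .$$

*Proof.* Put $S_k=p_1+\dots+p_k$, $t_k=(S_k-g)_+-(S_{k-1}-g)_+$, and
$$\chi_k=\min(1,e^{S_k-g})\prod_{i\le k}(1-Y_i).$$
Then $E[\chi_k\mid\mathcal F_{k-1}]=\chi_{k-1}(1-p_k)e^{p_k-t_k}$, and $1-p_k^2-t_k\le(1-p_k)e^{p_k-t_k}\le1$. Summing over $k$,
$$0\le Ee^{-g}-E\chi_n\le E\sum_kp_k^2+E(S_n-g)_+ .$$
Finally, $0\le\prod_i(1-Y_i)-\chi_n\le(g-S_n)_+$. ∎

### 4.2 The probability of inserting a rod

Let $n_c=\lfloor MN|c|\rfloor$. To each cell $c$ attach the following *items*, all independent:

* $n_c$ *single rods*, each uniform in $c$;
* one *overflow*, consisting of $k$ independent uniform rods in $c$, where $n_c+k$ is a Poisson variable of mean $zN|c|$ conditioned to be at least $n_c$.

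Since $z\le M/2$, we have $P(k+1)\le\frac12P(k)$. So an overflow is empty with probability at least $\frac12$, and its mean size is at most 1.

For a set $I$ of items, let $Z(I)$ be the probability that no two of its rods intersect. Let $P_I$ be the law conditioned on this event. For $J\subset I$, let $\rho_J$ be the profile whose value on $c$ is the number of single rods of $J$ in $c$, divided by $N|c|$. Define
$$\Phi_{I,J}(a)=P_I(a\text{ meets no rod of }J),\qquad\Delta_{I,J}(c)=\big|\log\langle\Phi_{I,J}\rangle_c+\langle T\rho_J\rangle_c\big|,$$
and put $\Phi_0=\frac12e^{-C_3}$.

**Proposition 4.3.** *Let $\delta>0$. If $h$ is small enough, and then $\varepsilon$ is small enough, the following holds for all $J\subset I$. We have $Z(I)>0$, and for every cell $c$ and every unit cube $Q$,*
$$\langle\Phi_{I,J}\rangle_c\ge\Phi_0,\qquad\sum_{c\subset Q\times S^2}|c|\,\Delta_{I,J}(c)\le\delta .$$

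*Proof.* We use induction on $|I|$, the empty set being trivial. By the inductive hypothesis, adding a single rod to a proper subset of $I$ multiplies $Z$ by at least $\Phi_0$. Adding an overflow multiplies it by at least $\frac12$. In particular $Z(I)>0$.

Fix $J$ and $Q$. Only rods centred in $5Q$ can meet a rod centred in $Q$. Under $P_I$, each overflow has density at most 2 with respect to its original law, so its mean size is at most 2. Ignoring the overflows therefore changes $\Phi_{I,J}$ by $o(1)$ in $L^1(Q\times S^2)$.

Let $X_1,\dots,X_n$ be the single rods of $J$ centred in $5Q$, with $X_k\in c_k$ and $n\le125MN$. Under $P_I$, their joint density with respect to their independent law is at most
$$Z(I\setminus\{X_1,\dots,X_n\})/Z(I)\le\Phi_0^{-n}.$$

*Entropy.* Take a cell partition of mesh $h'\le h$ that refines the given one, with averaging operator $\Pi'$. Let $\rho^\sharp$ be the random function equal to $\#\{k:X_k\in c'\}/(N|c'|)$ on each refined cell $c'$. Its Shannon entropy $H(\rho^\sharp)$ is $O(\log N)$.

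Let $g_k$ be the conditional density of $X_k$ given $\rho^\sharp,X_1,\dots,X_{k-1}$. By the chain rule, for small $\varepsilon$,
$$\sum_kE\int g_k\log(|c_k|g_k)\,da\le n\log(1/\Phi_0)+H(\rho^\sharp)\le CN. \tag{4.2}$$
Here $C$ does not depend on $h$ or $h'$.

Let $D=(h')^{-1/4}$. Write $g_k=g_k'+g_k''$, where $g_k''=g_k\mathbf 1\{|c_k|g_k>D\}$. Correspondingly, write $\lambda:=N^{-1}\sum_kg_k=\lambda'+\lambda''$. These functions are supported over $5Q$, and
$$0\le\lambda'\le DM,\qquad E\|\lambda''\|_1\le\frac C{\log D},\qquad E\|\Pi'\lambda-\rho^\sharp\|_1=o(1).$$
The second bound follows from (4.2) and $t\log t\ge-1$. The third holds because, for each $c'$, the sum $\sum_k(\mathbf 1\{X_k\in c'\}-\int_{c'}g_k)$ is a martingale with variance at most $n$.

*Poisson approximation.* Decompose
$$T_\varepsilon(\lambda-\rho^\sharp)=T_\varepsilon(1-\Pi')\lambda'+T_\varepsilon(1-\Pi')\lambda''+T_\varepsilon(\Pi'\lambda-\rho^\sharp).$$
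Use Lemma 4.1(2) for the first term and Lemma 4.1(1) for the others. This gives
$$E\|T_\varepsilon\lambda-T_\varepsilon\rho^\sharp\|_Q\le CD\sqrt{h'}+C/\log D+o(1).$$

For each $a$, apply Lemma 4.2 with $Y_k=\mathbf 1\{X_k\sim a\}$ and $g=T_\varepsilon\rho^\sharp(a)$. Then $p_k=N^{-1}T_\varepsilon g_k(a)$ and $\sum_kp_k=T_\varepsilon\lambda(a)$.

Split $p_k=p_k'+p_k''$ as above. We have $p_k'\le3D/(N|c_k|)=o(1)$ and $p_k^2\le p_kp_k'+p_k''$. Hence $E\int\sum_kp_k^2\,da\le C/\log D+o(1)$. Altogether,
$$\big\|\Phi_{I,J}-Ee^{-T_\varepsilon\rho^\sharp}\big\|_Q\le\frac{C}{\log(1/h')}+o(1). \tag{4.3}$$

*Conclusion.* First choose $h'$, and then $\varepsilon$, so small that the right side of (4.3) is at most $\Phi_0\min_c|c|$. Since $\Pi\rho^\sharp\le M$, Lemma 4.1(3) and Jensen's inequality give
$$\langle\Phi_{I,J}\rangle_c\ge e^{-C_3}-\Phi_0=\Phi_0 .$$

Next apply (4.3) to the unrefined partition, for which $\rho^\sharp=\rho_J\mathbf 1_{5Q}$ is deterministic. By Lemma 4.1(2), we may replace $T_\varepsilon\rho^\sharp$ by $\Pi T\rho_J$ at a cost $C\sqrt h+o(1)$. The logarithm is Lipschitz on $[\min(\Phi_0,e^{-2M}),1]$, so
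$$\sum_{c\subset Q\times S^2}|c|\,\Delta_{I,J}(c)\le C/\log(1/h)+o(1)\le\delta .$$
None of these choices depends on $I$, so the induction closes. ∎

We will use the proposition through the following *ordering rule*. Suppose a given collection of single rods in one unit cube is to be added to $J$, one at a time. The set $I$ is either fixed or always equal to the current $J$. Then there is an order for which
$$\text{the errors }\Delta_{I,J}(c)\text{ of the successive additions sum to at most }C\sqrt\delta\,N. \tag{4.4}$$
Indeed, add a rod whose cell has $\Delta_{I,J}(c)\le\sqrt\delta$ as long as one is available. When none is, the remaining rods lie in cells of total measure at most $\sqrt\delta$. There are at most $M\sqrt\delta N$ of them, and $\Delta$ is uniformly bounded.

### 4.3 The coarse-grained weight

A *discrete profile* takes on each cell $c$ a constant value $k_c/(N|c|)$, with $k_c\in\{0,\dots,n_c\}$. A rod configuration determines one: $k_c$ is the number of rods in $c$, truncated at $n_c$.

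Let $W(\rho)$ be the contribution to $\Xi$ of the configurations with discrete profile $\rho$. Define the *remainder* $R$ by
$$W(\rho)=\exp\big(-N[F(\rho)-R(\rho)]\big).$$
Then $R(0)=0$, and $R$ is invariant under block translations.

**Proposition 4.4.** *Fix $\ell\ge2$ and $\delta>0$. If $|z-z_0|$ and $h$ are small enough, and then $\varepsilon$ is small enough, the following hold for all large $L$, with thresholds independent of $L$.*

* **(R1)** *Changing $\rho$ in one block changes $R$ by at most $\delta$.*
* **(R2)** *$R(\rho_{A\cup B})=R(\rho_A)+R(\rho_B)$ if $A,B\subset\mathbb T$ are at distance at least 2.*
* **(R3)** *If $\rho$ is a random discrete profile whose law is invariant under block translations, then for every $V\subset\mathbb T$,*
$$E\,R(\rho_{V^c})\ge\frac{|V^c|}{|\mathbb T|}\,E\,R(\rho)-\delta|\partial V| .$$

*Proof.* (R2) holds because rods in nonadjacent blocks cannot meet and $T$ has range 1. It suffices to prove (R1) and (R3) with $\delta$ replaced by an absolute multiple of $\delta$.

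Let $I(\rho)$ consist of the first $k_c$ single rods of each cell, together with the overflows of the cells where $k_c=n_c$. Then $W(\rho)=Z(I(\rho))\prod_cW_c$. Here $W_c=(zN|c|)^{k_c}/k_c!$ if $k_c<n_c$, and $W_c=\sum_{k\ge n_c}(zN|c|)^k/k!$ otherwise. So $R=R_1+R_2$, where
$$R_1=\sum_c\Big(N^{-1}\log W_c+\int_c\phi(\rho)\Big),\qquad R_2=N^{-1}\log Z(I(\rho))+\mathcal E(\rho).$$
The term $R_1$ is additive over blocks. By Stirling's formula each block contributes at most $\ell^3M|\log(z/z_0)|+o(1)$ in absolute value. It remains to treat $R_2$.

*(R1).* Adding to $J$ a single rod in $c$ changes $\log Z(J)$ by $\log\langle\Phi_{J,J}\rangle_c$. It changes $N\mathcal E(\rho_J)$ by
$$\langle T\rho_J\rangle_c+O\big(1/(N|c|)\big). \tag{4.5}$$
Adding an overflow changes $\log Z$ by at most $\log2$. Fill an empty block one unit cube at a time, using (4.4) with a sufficiently small parameter. Then $R_2$ changes by at most $\delta$, which proves (R1).

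*(R3).* Fix $\rho$ and let $I=I(\rho)$. For $A\subset\mathbb T$, let $\mathcal D(A)$ be the relative entropy of the $P_I$-marginal of the items in $[A]$, with respect to their independent law. Set
$$\mathcal G(A)=\mathcal E(\rho_A)-N^{-1}\mathcal D(A),\qquad\mathcal G(v\mid A)=\mathcal G(A\cup\{v\})-\mathcal G(A)\quad(v\notin A).$$
We have $\mathcal D(\mathbb T)=-\log Z(I)$. Also $\mathcal D(A)\ge-\log Z(I(\rho_A))$, since the marginal is supported on configurations without intersections. Thus
$$\mathcal G(\mathbb T)=R_2(\rho),\qquad\mathcal G(A)\le R_2(\rho_A).$$
We need two facts.

(i) *If $A\subset A'$ and no vertex of $A'\setminus A$ is adjacent to $v$, then $\mathcal G(v\mid A')\le\mathcal G(v\mid A)$.* The two increments of $\mathcal E$ agree. The increment of $\mathcal D$ is a conditional relative entropy, which increases under further conditioning by convexity.

(ii) *For every $A$, $\mathcal G(v\mid A)\le\delta$.* Reveal the single rods of $Q_v$ in the order (4.4), and then its overflows. Let $J$ be the set of items revealed before a given single rod in $c$, including all items in $[A]$. Given $J$, this rod lies in the part of $c$ not excluded by $J$. By Jensen's inequality its expected conditional relative entropy is at least $-\log\langle\Phi_{I,J}\rangle_c$. The overflows contribute nonnegative terms. Now (ii) follows from (4.4) and (4.5).

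Order $\mathbb T$ uniformly at random, independently of $\rho$, and let $P_v$ be the set of predecessors of $v$. By translation invariance, for every $v$,
$$E\,\mathcal G(v\mid P_v)=\bar g:=E\,R_2(\rho)/|\mathbb T|,$$
and $|\bar g|\le\delta$ by the proof of (R1). Telescoping and using (i) and (ii),
$$\mathcal G(\mathbb T)-\mathcal G(V^c)=\sum_{v\in V}\mathcal G(v\mid V^c\cup P_v)\le\sum_{v\in V\setminus\partial V}\mathcal G(v\mid P_v)+\delta|\partial V| .$$
Taking expectations gives $E\,R_2(\rho_{V^c})\ge E\,\mathcal G(V^c)\ge\bar g|V^c|-2\delta|\partial V|$. ∎

## 5. The Peierls estimate

In this section $C$ denotes absolute constants. Fix a small absolute constant $\gamma$, and take $\ell$, $\tau$ and the labels from Proposition 3.2. Choose $\alpha\in(0,1)$ with $C_1\ell^2\alpha\le\gamma\tau$, and then any $\delta\in(0,\gamma\alpha\tau]$.

Take $|z-z_0|$ and $h$ small, and then $\varepsilon$ small, so that (R1)–(R3) hold together with the following two conditions.

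* There are at most $e^{\delta N}$ discrete profiles on one block.
* Each $m\in\mathcal M$ has a discrete approximation $m^h$, obtained by averaging and rounding. It is so close to $m$ that replacing minimizers by their approximations changes $e$ by at most $\delta/\ell^3$ pointwise, and that $\theta_v(m^h)=j$ for $m\in\mathcal M_j$.

Put
$$\mathcal H_V(\rho)=\sum_{v\in V}e_v(\rho)-R(\rho_V).$$
Under $\mathbb P$, the discrete profile has law proportional to $e^{-N\mathcal H_{\mathbb T}}$.

**Theorem 5.1.** *For $\varepsilon$ small enough, uniformly in $L$, and for all $v,v'\in\mathbb T$,*
$$\mathbb P(\theta_v=\theta_{v'}\ne0)\ge1-Ce^{-N\tau/2}.$$

For $V\subset\mathbb T$, define
$$Y(V)=\sum_\rho e^{-N\mathcal H_V(\rho)},$$
where the sum is over discrete profiles supported on $[V^{(2)}]$ with $\theta_v\ne0$ for all $v\in\partial V$. Let $\nu_V$ be the associated probability measure. Write $Y(\mathbb T)=e^{N\psi|\mathbb T|}$.

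Since $e_v\ge0$ and $|R|\le\delta|\mathbb T|$, we have $\psi\le2\delta$. The single profile $m^h$ gives $\psi\ge-2\delta$. Thus
$$|\psi|\le2\delta,\qquad\varepsilon L^{-3}\log\Xi=p_0+\psi/\ell^3. \tag{5.1}$$

Let $\sigma=\tau/100$. We will prove that every $V\subset\mathbb T$ satisfies
$$Y(V)\le\exp N\big(\psi|V|+\sigma|\partial V|\big). \tag{5.2}$$

**Lemma 5.2.** *Let $V$ be connected. Suppose that all its proper subsets satisfy (5.2), and that $Y(V)\ge\exp N(\psi|V|+\sigma|\partial V|)$. Then for all $v,v'\in V$,*
$$\nu_V(\theta_v=\theta_{v'}\ne0)\ge1-Ce^{-N\tau/2}.$$

*Proof.* A *contour* is a connected component of $\{v\in V:\theta_v=0\}$. Contours do not meet $\partial V$.

Suppose $\Gamma$ is a contour of $\rho$. All neighbours of $\Gamma$ have nonzero labels. So the restriction of $\rho$ to $[(V\setminus\Gamma)^{(2)}]$ occurs in the sum $Y(V\setminus\Gamma)$. This restriction map is at most $e^{125\delta N|\Gamma|}$-to-one. Moreover,
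$$\mathcal H_V\ge\mathcal H_{V\setminus\Gamma}+(\tau-\delta)|\Gamma|,\qquad|\partial(V\setminus\Gamma)|\le|\partial V|+26|\Gamma| .$$
The hypotheses now give
$$\nu_V(\Gamma\text{ is a contour})\le e^{-N(\tau-126\delta)|\Gamma|}\frac{Y(V\setminus\Gamma)}{Y(V)}\le e^{-N(\tau-128\delta-26\sigma)|\Gamma|}\le e^{-N\tau|\Gamma|/2}. \tag{5.3}$$

We claim that if $\theta_v=\theta_{v'}\ne0$ fails, then some contour $\Gamma$ comes within distance $|\Gamma|+2$ of $v$ or $v'$. This is clear if either label is 0.

Otherwise, let $A$ be the component of $v$ among the vertices of $V$ with nonzero label. The label is constant on $A$, so $v'\notin A$. A path from $v$ to $v'$ within $V$ therefore uses an odd number of edges between $A$ and contours. Hence, for some contour $\Gamma$, it uses an odd number of edges from the set $E_\Gamma$ of edges between $A$ and $\Gamma$.

A triangle containing an edge of $E_\Gamma$ has its third vertex in $A\cup\Gamma$, so it contains exactly two such edges. Deforming a path across a triangle therefore preserves this parity.

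Suppose $v$ and $v'$ are both farther than $|\Gamma|+2$ from $\Gamma$. Then they lie outside the smallest box containing $\Gamma^{(1)}$, and this box does not wrap around the torus. Each passage of the path through the box can be deformed across triangles into the surface of the box. The new path uses no edge of $E_\Gamma$, a contradiction. This proves the claim.

There are at most $C^k$ connected sets of size $k$ within distance $k+2$ of $v$ or $v'$. Summing (5.3) over them proves the lemma. ∎

**Proof of (5.2).** Equality holds for $\emptyset$ and $\mathbb T$. Suppose (5.2) fails, and let $V$ be a counterexample of least cardinality. Then $\partial V\ne\emptyset$.

*Step 1: $V$ is almost purely in one phase.* If $V$ split into two nonempty parts $V_1,V_2$ with no adjacency between them, (R2) would give $Y(V)\le Y(V_1)Y(V_2)$. Since $|V|$ and $|\partial V|$ would be additive, this contradicts minimality. So $V$ is connected and Lemma 5.2 applies.

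Fix $v_0\in\partial V$, and choose $j$ with $\nu_V(\theta_{v_0}=j)\ge1/q$. Let $\rho'$ have the law $\nu_V$ conditioned on this event. For small $\varepsilon$,
$$P(\theta_v(\rho')\ne j)\le Cqe^{-N\tau/2}\le\alpha\qquad(v\in V). \tag{5.4}$$
Its Shannon entropy satisfies
$$N^{-1}H(\rho')-E\,\mathcal H_V(\rho')\ge N^{-1}\log\frac{Y(V)}q\ge\psi|V|+\sigma|\partial V|-\delta. \tag{5.5}$$

*Step 2: a background in the same phase.* Let $b_A(\rho)=\#\{v\in A:\theta_v(\rho)\ne j\}$. For $t\ge0$, let $\mu_t$ be the law proportional to $e^{-N(\mathcal H_{\mathbb T}+tb_{\mathbb T})}$, with normalization $e^{N\psi_t|\mathbb T|}$. It is invariant under block translations, and
$$\psi_0=\psi,\qquad-\tfrac d{dt}\psi_t=\mu_t(\theta_0\ne j).$$
The profile $m^h$, with $m\in\mathcal M_j$, shows that $\psi_t\ge-2\delta$ for all $t$. Hence there is a least $t\ge0$ with $\mu_t(\theta_0\ne j)\le\alpha$. For this $t$,
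$$\psi_t\le\psi-\alpha t,\qquad t\le4\delta/\alpha\le4\gamma\tau. \tag{5.6}$$

Let $\rho$ have law $\mu_t$ and be independent of $\rho'$. Then
$$\psi_t|\mathbb T|=N^{-1}H(\rho)-E[\mathcal H_{\mathbb T}(\rho)+tb_{\mathbb T}(\rho)].$$
Since $H(\rho)\le\delta N|\mathbb T|$ and $R\le\delta|\mathbb T|$, this implies
$$E\,e_v(\rho)\le4\delta. \tag{5.7}$$
The same argument gives (5.7) under $\mu_0$.

Shearer's inequality [26], applied to the translates of $V^c$, gives $H(\rho_{V^c})\ge\frac{|V^c|}{|\mathbb T|}H(\rho)$. Together with (R3) and translation invariance, this yields
$$N^{-1}H(\rho_{V^c})-E[\mathcal H_{V^c}(\rho)+tb_{V^c}(\rho)]\ge\psi_t|V^c|-\delta|\partial V|. \tag{5.8}$$

*Step 3: pasting.* Let $U=\mathbb T\setminus(V^c)^{(2)}$ and $B=(\partial V)^{(5)}$. Then
$$|B|\le C|\partial V|,\qquad U^{(2)}\subset V,\qquad(U^c)^{(2)}\subset V^c\cup B,\qquad\partial U\subset V\cap(\partial V)^{(2)}.$$
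Apply Proposition 3.2(b) to $U,\rho,\rho'$, and replace the inserted minimizers by their discrete approximations. We obtain a random discrete profile $\tilde\rho$ that equals $\rho'_V+\rho_{V^c}$ outside $[(\partial V)^{(3)}]$.

The profile $\tilde\rho$ determines the independent variables $\rho'_{V\setminus B}$ and $\rho_{V^c\setminus B}$. Also, $\rho'$ is supported on $[V\cup B]$. Hence
$$H(\tilde\rho)\ge H(\rho')+H(\rho_{V^c})-2\delta N|B| .$$
Emptying the blocks of $B$ and using (R1) and (R2) gives
$$R(\tilde\rho)\ge R(\rho'_V)+R(\rho_{V^c})-2\delta|B| .$$
Locality of the labels and (5.4) give
$$E\,b_{\mathbb T}(\tilde\rho)\le\alpha|V|+E\,b_{V^c}(\rho)+|B| .$$
Finally, $E\,n_{\rm mis}\le2\alpha|\partial U|$. So Proposition 3.2(b) and (5.7) give
$$E\sum_{v\in\mathbb T}e_v(\tilde\rho)\le E\sum_{v\in V}e_v(\rho')+E\sum_{v\in V^c}e_v(\rho)+\big(5\delta+\gamma\tau+12C_1\ell^2\alpha\big)|B| .$$

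Insert these four bounds into the Gibbs variational principle, and use (5.5), (5.6) and (5.8):
$$\begin{aligned}\psi_t|\mathbb T|&\ge N^{-1}H(\tilde\rho)-E[\mathcal H_{\mathbb T}(\tilde\rho)+tb_{\mathbb T}(\tilde\rho)]\\&\ge\psi_t|V^c|+(\psi-\alpha t)|V|+(\sigma-C\gamma\tau)|\partial V|\\&\ge\psi_t|\mathbb T|+\big(\tfrac1{100}-C\gamma\big)\tau|\partial V| .\end{aligned}$$
For $\gamma$ small this is a contradiction, which proves (5.2). ∎

Theorem 5.1 now follows from Lemma 5.2 with $V=\mathbb T$. ∎

## 6. Proofs of the main theorems

### Theorems D and A

The components are finite in number by Lemma 2.1. In Section 5, $\delta$ and $h$ can be taken arbitrarily small with $\ell$ and $\tau$ fixed. So (5.1) gives the statement about the pressure.

Let $\rho$ be the discrete profile of the rod configuration. Set $\Theta=\theta_0(\rho)$, or $\Theta=1$ if this label is 0. Fix $x\in Q_v$ and a small $\eta'>0$, and take a cube of fixed size containing both $5Q_v$ and $x+[0,r)^3$.

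Apply (5.7) for $\mu_0$, Markov's inequality and Lemma 3.1. If $\delta$ is small, then with probability at least $1-\eta'$ the profile $\rho$ is within $\eta'$ of some $m\in\mathcal M$, in $L^1$ on this cube. On that event $m\in\mathcal M_{\theta_v}$, by Proposition 3.2(a). By Theorem 5.1, $\theta_v=\Theta$ except with probability $Ce^{-N\tau/2}$.

Since $\rho\le M$, the average of $\rho$ over $x+[0,r)^3$ has expected distance at most $C\eta'+o(1)$ from $\mathcal M_\Theta$. Given $\rho$, the rods have law $P_{I(\rho)}$, under which each overflow has mean size at most 2. So the expected distance between this average and $\omega_{r,x}$ is at most $Mh+o(1)$.

This proves Theorem D. Taking $z=z_0$ gives Theorem A. ∎

### Theorem B

Define
$$z_\varepsilon=\sup\{z:d_\varepsilon^-(z)\le\tfrac12(d_I+d_N)\}.$$
The convex functions $p_\varepsilon$ of $\log z$ converge to $p_0$. The slopes of $p_0$ are at most $d_I$ below $z_*$ and at least $d_N$ above it. Hence $z_\varepsilon\to z_*$.

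Apply Theorem D at $z_0=z_*$, with $\eta<(d_N-d_I)/8$ and $\mathcal M_1=\{d_I\}$. Let $X$ be $\varepsilon L^{-3}$ times the number of rods. It is the average over $x$ of the mass of $\omega_{r,x}$. So for $|z-z_*|\le\zeta$,
$$\mathbb E\big[|X-d_I|\,;\,\Theta=1\big]\le\eta,\qquad\mathbb E\big[(d_N-X)_+\,;\,\Theta\ne1\big]\le\eta. \tag{6.1}$$

Fix a small $\varepsilon$ and let $L\to\infty$. By the exponential Chebyshev inequality, the distance from $X$ to $[d_\varepsilon^-(z),d_\varepsilon^+(z)]$ tends to 0 in probability. One of the events $\Theta=1$ and $\Theta\ne1$ has probability at least $\frac12$. So wherever $p_\varepsilon$ is differentiable in this range of $z$, its derivative $d_\varepsilon(z)$ satisfies
$$|d_\varepsilon(z)-d_I|\le2\eta\qquad\text{or}\qquad d_\varepsilon(z)\ge d_N-2\eta .$$
The first alternative holds below $z_\varepsilon$ and the second above it. Letting $z\to z_\varepsilon$ from each side gives
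$$|d_\varepsilon^-(z_\varepsilon)-d_I|\le2\eta,\qquad d_\varepsilon^+(z_\varepsilon)\ge d_N-2\eta .$$
This proves the jump in the density.

For $z<z_\varepsilon$, monotonicity gives $d_\varepsilon^+(z)\le d_I+2\eta$. Then (6.1) implies
$$\limsup_{L\to\infty}\mathbb P(\Theta\ne1)\le2\eta/(d_N-d_I).$$
For $z>z_\varepsilon$, the same bound holds for $\mathbb P(\Theta=1)$. Since $\eta$ is arbitrary, Theorem D now gives the two statements about $\omega_{r,0}$. ∎

### Theorem C

Fix $\beta>0$. A trial function of mass $t=z^{1/4}$, constant on a cap of radius $1/t$, has
$$f_z\le t\log(Ct^3/z)+t\le-t$$
for large $z$.

Let $m$ be a minimizer with mass $\bar m$. Then $z^{1/4}\le p_0(z)=\bar m+\frac12\langle m,Km\rangle\le\bar m+\bar m^2$, so $\bar m\ge z^{1/8}/2$. The Euler–Lagrange equation and Jensen's inequality give
$$\langle m,Km\rangle=\int m\log(z/m)\,du\le\bar m\log(z/\bar m).$$
Thus the probability measure $\mu=m\,du/\bar m$ satisfies $\iint|u\times u'|\,d\mu\,d\mu\to0$ as $z\to\infty$, uniformly over minimizers. So $\mu$ concentrates near $\pm n$ for some unit vector $n$.

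Rotating $\mu$ changes $f_z$ only through the term $-\beta\bar m\int\sum_iu_i^4\,d\mu$. Minimality therefore forces $\sum_in_i^4\to1$. For large $z$, each minimizer thus has a unique axis $i$ with $\int u_i^2\,d\mu>0.99$. By continuity, this axis is constant on each component of $\mathcal M(z)$.

By Theorem D with $r=1$, the union of the three events $A_i(0)\cap A_i(x)$ has probability tending to 1 as $\varepsilon\to0$, uniformly in $x$ and in large $L$. The events $A_i(0)$ are disjoint and equally likely, so each of the three has probability at most $\frac13$. Each probability therefore tends to $\frac13$. ∎
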